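\documentclass[11pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\dv}{\,\mathrm{dv}}
\newcommand{\da}{\,\mathrm{da}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bM}{\overline M}
\newcommand{\dM}{\partial_c M}

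\begin{document}

\title[Capillary graphs, removable sets and Ricci lower bounds]{Capillary graphs, removable sets and Ricci lower bounds on incomplete Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much geodesic completeness is needed in the comparison geometry of the Ricci curvature. Let $M$ be an $n$-dimensional Riemannian manifold with $\ric\ge K$. We prove that its metric completion is an $\RCD(K,n)$ space if $M$ has finitely many ends, each $q$-parabolic for some $q>2$, or if its Cauchy boundary has zero lower Minkowski content in codimension $2$. No doubling, Poincar\'e or Sobolev inequality is assumed. In particular the Bishop--Gromov, Myers and splitting theorems hold, and almost every pair of points is joined by a minimizing geodesic of $M$.

For uniformly Euclidean metrics on a closed manifold we prove that a Ricci lower bound extends across every closed set of zero $(n-2)$-dimensional Hausdorff measure. We also prove that it passes to almost everywhere limits when the curvature deficit tends to zero merely in $L^1$. Consequently, distributional Ricci lower bounds imply synthetic ones in the whole Geroch--Traschen class. The exponent $q=2$, the codimension $2$ and the space $L^1$ are sharp thresholds.

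The proofs replace the Bochner formula by the Jacobi equation on a capillary graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Basic notation}

Throughout, $(M,g)$ is a connected Riemannian manifold without boundary, of dimension $n\ge2$, with measure $\dv$ and length distance $\dist$. We write $\bM$ for its metric completion and $\dM=\bM\setminus M$ for its Cauchy boundary, to which we give measure zero. The open $r$-neighborhood of a point or of a set $E$ is $B_r(E)$, and $o\in M$ is a fixed origin. The Laplacian is $\Delta=\dive\nabla$. For $\lambda>0$, we denote by $R_\lambda=(\lambda-\Delta)^{-1}$ the resolvent of its Friedrichs extension.

We use the following form of the Riemannian curvature-dimension condition.

\begin{definition}\label{def:RCD}
A complete separable metric space $(X,d)$ with a Borel measure $m$ of full support is an $\RCD(K,n)$ space if:
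\begin{enumerate}
\item[(R1)] $m(B_R(o))\le Ce^{CR^2}$ for some $o\in X$, some $C>0$ and all $R$;
\item[(R2)] the Cheeger energy $\int|\nabla u|^2dm$ is a quadratic form;
\item[(R3)] every $u\in W^{1,2}$ with $|\nabla u|\le1$ has a $1$-Lipschitz representative;
\item[(R4)] for all $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$, and all $0\le\vp\in D(\Delta)$ with $\vp,\Delta\vp\in L^\infty$,
\begin{equation}\label{BE}\tag{BE}
\frac12\int|\nabla u|^2\Delta\vp\,dm\ \ge\ \int\vp\Big(\frac{(\Delta u)^2}{n}+\langle\nabla\Delta u,\nabla u\rangle+K|\nabla u|^2\Big)dm .
\end{equation}
\end{enumerate}
\end{definition}

Here the Cheeger energy is the $L^2$-relaxation of the integral of the squared slope of Lipschitz functions, $W^{1,2}$ is its domain and $\Delta$ is its generator. By \cite{AGS,EKS,AMS,CM,Li}, these conditions are equivalent to (R2) together with the condition $\mathrm{CD}(K,n)$ of Lott, Sturm and Villani.

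\subsection{The extension problem for Ricci lower bounds}

S. Pigola, D. Valtorta and G. Veronelli \cite{PVV} proved that complete manifolds are $L^p$-Positivity Preserving for $1<p<\infty$: an $L^p$ solution of $(1-\Delta)u\ge0$ is non-negative. They then asked how far completeness can be weakened. They showed that it is enough to have finitely many ends, each $q$-parabolic for some $q>2p/(p-1)$, and that $2p/(p-1)$ is the critical codimension for a removed set.

We ask the same question for the theorems that depend on the Ricci curvature.

\begin{problem}\label{prob}
Suppose that $\ric\ge K$ on $M$. How small must $\dM$ be for $(\bM,\dist,\dv)$ to be an $\RCD(K,n)$ space?
\end{problem}

The two questions are closely linked. If $u=R_\lambda f$, the Bochner formula gives
\[
(\lambda+K-\Delta)|\nabla u|\le|\nabla f|\quad\text{on }M,
\]
and the heart of Problem \ref{prob} is to deduce that $|\nabla u|$ is bounded. A priori $|\nabla u|$ is only in $L^2$, so positivity preservation requires codimension $4$. The obvious obstruction, a cone angle larger than $2\pi$, occurs in codimension $2$. The closest earlier results are the following.

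\begin{itemize}
\item If $\Delta$ is essentially self-adjoint, the Bakry--\'Emery gradient estimates follow by a density argument; see \cite[Chapter 3]{BGL}. This is again a codimension $4$ condition.
\item J. Bertrand, C. Ketterer, I. Mondello and T. Richard \cite{BKMR} solved the problem for compact stratified spaces with iterated edge metrics. There the condition is that all cone angles in codimension $2$ be at most $2\pi$.
\item S. Honda \cite{Ho} gave a criterion for compact spaces whose singular set has zero capacity. Its hypotheses include the Lipschitz regularity of eigenfunctions. See also \cite{HS} for criteria involving doubling and Poincar\'e inequalities.
\item X. Dai, C. Wang, L. Wang and G. Wei \cite{DWWW} treated uniformly Euclidean metrics that are singular at points or along suitable unions of submanifolds, in connection with a conjecture of R. Schoen on scalar curvature.
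\item For more general singular sets of uniformly Euclidean metrics, the best result we know of requires codimension larger than $3-\frac1{n-1}$. It is due to G. Antonelli and G. Sz\'ekelyhidi \cite{AS}; we quote this recent preprint from memory.
\end{itemize}

We show that the threshold is $2$ in every dimension, with no assumption on the form of the metric near the singular set.

\subsection{Incomplete manifolds and the RCD condition}

The following notion allows us to treat complete and parabolic ends together.

\begin{definition}
Let $2\le q<\infty$. We call $M$ \emph{$q$-complete} if, for every compact $D\subset M$ and every $\ve>0$, there is a compactly supported Lipschitz function $\eta:M\to[0,1]$ such that
\[
\eta=1\text{ on }D,\qquad |\nabla\eta|\le\ve+b\quad\text{for some }b\ge0\text{ with }\|b\|_{L^q}\le\ve .
\]
\end{definition}

If $2\le s<q$, then $\int_{\{b>\ve\}}b^s\le\ve^{s-q}\int b^q\le\ve^s$. Hence $q$-completeness implies $s$-completeness. For the same reason, a manifold with finitely many ends $E_j$, each $q_j$-parabolic with $q\le q_j\le\infty$, is $q$-complete. This is the setting of \cite[Theorem 5.1]{PVV}. Another example is $N\setminus S$, where $(N,h)$ is complete, $S$ is closed with Hausdorff dimension less than $n-q$, and the metric of $N\setminus S$ is uniformly equivalent to $h$.

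\begin{theorem}\label{th:A}
Let $(M,g)$ satisfy $\ric\ge K$. Assume one of the following:
\begin{enumerate}
\item[(a)] $M$ is $q$-complete for some $q>2$;
\item[(b)] for every $R>0$,
\[
\liminf_{r\to0}\ r^{-2}\,\vol\big(B_r(\dM)\cap B_R(o)\big)=0 .
\]
\end{enumerate}
Then $(\bM,\dist,\dv)$ is an $\RCD(K,n)$ space.
\end{theorem}

We do not assume that $\bM$ is locally compact or that its balls have finite volume. These facts are part of the conclusion.

\begin{corollary}\label{cor:comparison}
Under the assumptions of Theorem \ref{th:A}, the following hold.
\begin{enumerate}
\item[(i)] Every $x\in M$ is joined to almost every $y\in M$ by a minimizing geodesic contained in $M$.
\item[(ii)] The Bishop--Gromov inequality holds for all balls of $\bM$. If $K>0$, then $\bM$ is compact and has diameter at most $\pi\sqrt{(n-1)/K}$.
\item[(iii)] If $K=0$ and $\bM$ contains a line, then $\bM$ splits off a factor $\rr$ isometrically.
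\end{enumerate}
\end{corollary}

Property (i) is a separate hypothesis, that of \emph{mild singularities}, in R. Bamler's theory of singular spaces \cite{Ba}.

\subsection{Removable sets and integral curvature bounds}

Let $(N,h)$ be a closed connected $n$-dimensional Riemannian manifold. A measurable metric $g$ on $N$ is \emph{uniformly Euclidean} if, for some $\Lambda\ge1$,
\begin{equation}\label{UE}
\Lambda^{-1}h\le g\le\Lambda h .
\end{equation}
It defines a measure $\dv_g$ and a distance
\[
d_g(x,y)=\sup\{u(x)-u(y):\ u\text{ Lipschitz},\ |du|_g\le1\text{ a.e.}\}.
\]
For such metrics the Minkowski content can be replaced by the Hausdorff measure.

\begin{theorem}\label{th:B}
Let $S\subset N$ be a closed set with $\mathcal H^{n-2}(S)=0$. Let $g$ be a uniformly Euclidean metric which is smooth and satisfies $\ric\ge K$ on $N\setminus S$. Then $(N,d_g,\dv_g)$, which is the metric completion of $(N\setminus S,g)$, is an $\RCD(K,n)$ space.
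\end{theorem}

This is a special case of a stability theorem. For a smooth metric $g$, let $\rho_g$ be the smallest non-negative function such that $\ric_g\ge(K-\rho_g)g$.

\begin{theorem}\label{th:C}
Let $g_k$ be smooth metrics on $N$ which satisfy \eqref{UE} with a fixed $\Lambda$ and converge almost everywhere to $g$. Suppose that there are finite, possibly empty, unions of $h$-balls $U_k=\bigcup_jB_{r_{k,j}}(x_{k,j})$ such that
\begin{equation}\label{deficit}
\sum_jr_{k,j}^{\,n-2}+\int_{N\setminus U_k}\rho_{g_k}\dv_{g_k}\longrightarrow0 .
\end{equation}
Then $(N,d_g,\dv_g)$ is an $\RCD(K,n)$ space.
\end{theorem}

Already the case $U_k=\emptyset$ lies outside the usual theory of integral Ricci bounds. That theory needs no hypothesis like \eqref{UE}, but it requires $\rho_{g_k}$ to be small in $L^p$ with $p>n/2$, or in a Kato norm; see \cite{PW,Ke,CMT}.

A uniformly Euclidean metric of class $W^{1,2}$ is called a \emph{Geroch--Traschen metric} \cite{GeT}. Its Ricci tensor is a well defined distribution. For continuous metrics in this class, the next statement is due to A. Mondino and V. Ryborz \cite{MR}.

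\begin{corollary}\label{cor:GT}
If a Geroch--Traschen metric $g$ on $N$ satisfies $\ric_g\ge Kg$ in the sense of distributions, then $(N,d_g,\dv_g)$ is an $\RCD(K,n)$ space.
\end{corollary}

All the proofs rest on one idea. We approximate the equation $(\lambda-\Delta)u=f$ by an equation of prescribed mean curvature for the graph of $\tau u$, with $\tau$ small (Section \ref{sec:graphs}). The Bochner formula becomes the Jacobi equation for the vertical component $\Theta$ of the unit normal. Nothing is known a priori about how $|\nabla u|^2\dv$ concentrates near the singular set. By contrast, $\Theta$ times the area measure of the graph is exactly $\dv$. The cost of cutting off the singular set therefore depends only on the size of that set.

Theorem \ref{th:A} is proved in Sections \ref{sec:lip} and \ref{sec:bochner}, and Theorems \ref{th:B} and \ref{th:C} in Section \ref{sec:UE}. Section \ref{sec:sharp} shows that the thresholds are sharp. Section \ref{sec:appl} contains the proofs of the corollaries.

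\section{Approximation by capillary graphs}\label{sec:graphs}

In this section $(P,g)$ is a smooth closed $n$-dimensional Riemannian manifold. Given $f\in C^\infty(P)$, $\lambda>0$ and $0<\tau\le1$, consider the capillarity equation
\begin{equation}\label{cap}
\lambda u-\dive\frac{\nabla u}{W}=f,\qquad W=\sqrt{1+\tau^2|\nabla u|^2}.
\end{equation}
Let $\Sigma\subset P\times\rr$ be the graph of $\tau u$. Its upward unit normal is $\nu=(-\tau\nabla u,1)/W$, and its mean curvature is
\[
H=\dive(\tau\nabla u/W)=\tau(\lambda u-f).
\]
We identify $\Sigma$ with $P$, endowed with the metric $g+\tau^2du^2$ and the measure $\da=W\dv$. The angle function $\Theta=\langle\nu,\partial_t\rangle=1/W$ then satisfies
\begin{equation}\label{mass}
\Theta\da=\dv .
\end{equation}
Operators of $\Sigma$ carry a subscript $\Sigma$; all others refer to $g$. For a function $\chi$ on $P$, the formula for the Laplacian of a restriction gives
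\begin{equation}\label{restr}
|\nabla_\Sigma\chi|\le|\nabla\chi|,\qquad|\Delta_\Sigma\chi|\le n|\Hess\chi|+|H||\nabla\chi| .
\end{equation}

The use of $\Theta$ to estimate gradients is classical \cite{BDM,Ko}. For graphs over complete manifolds with a Ricci lower bound, see \cite{CMMR}.

\begin{lemma}\label{lem:cap}
Equation \eqref{cap} has a smooth solution. It satisfies
\begin{equation}\label{energy}
\lambda\|u\|_\infty\le\|f\|_\infty,\qquad\int_P\Big(\lambda u^2+\frac{|\nabla u|^2}{W}\Big)\dv=\int_Pfu\dv\le\frac{\|f\|_2^2}{\lambda},
\end{equation}
and
\begin{equation}\label{jacobi}
-W\Delta_\Sigma\Theta\ \ge\ \tau^2\left(\frac{(\lambda u-f)^2}{n}+\frac{\langle\nabla(\lambda u-f),\nabla u\rangle}{W}+\frac{\ric(\nabla u,\nabla u)}{W^2}\right).
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a smooth solution. The maximum principle and an integration by parts give \eqref{energy}. Since $\partial_t$ is parallel, $\Theta$ satisfies the Jacobi equation
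\[
-\Delta_\Sigma\Theta=\big(|\mathrm{II}|^2+\ric_{P\times\rr}(\nu,\nu)\big)\Theta+\langle\nabla_\Sigma H,\partial_t\rangle .
\]
We have $|\mathrm{II}|^2\ge H^2/n$ and $\langle\nabla_\Sigma H,\partial_t\rangle=\tau\langle\nabla H,\nabla u\rangle/W^2$. Multiplying by $W$ gives \eqref{jacobi}.

For existence, apply the continuity method to the data $sf$, $s\in[0,1]$. The linearized operator has the form $\lambda-\dive(B\nabla\,\cdot)$ with $B$ positive definite, so it is invertible. Choose $\kappa_P\ge0$ with $\ric\ge-\kappa_P$ on $P$. At a maximum point of $|\nabla u|$ we have $\Delta_\Sigma\Theta\ge0$, so \eqref{jacobi} gives
\[
\lambda|\nabla u|\le|\nabla f|+\kappa_P|\nabla u|/W\le\|\nabla f\|_\infty+\kappa_P/\tau .
\]
The equation is thus uniformly elliptic along the path. The H\"older estimate for the gradient \cite[Theorem 13.1]{GT} and the Schauder estimates complete the proof.
\end{proof}

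The last gradient bound depends on $\kappa_P$ and is used only for existence. Our uniform estimates come from the following Caccioppoli inequality.

\begin{lemma}\label{lem:caccio}
Let $0<\theta<1$. Let $\phi\in C^1((0,\theta])$ be integrable, with $\phi'<0$ and $\phi(\theta)=0$. Extend $\phi$ by zero to $(0,1]$ and put $\Phi(t)=\int_0^t\phi$. Then, for every smooth $\chi\ge0$ and every Lipschitz $\eta$,
\begin{equation}\label{caccio}
-\int_P\chi\eta^2\phi(\Theta)\,\Delta_\Sigma\Theta\da\le\int_{\{\Theta<\theta\}}\chi\,\frac{\phi(\Theta)^2}{|\phi'(\Theta)|}\,|\nabla\eta|^2\da-\int_P\Phi(\Theta)\dive_\Sigma(\eta^2\nabla_\Sigma\chi)\da .
\end{equation}
\end{lemma}

\begin{proof}
After an integration by parts, the left-hand side equals
\[
\int_{\{\Theta<\theta\}}\chi\Big(\eta^2\phi'|\nabla_\Sigma\Theta|^2+2\eta\phi\,\langle\nabla_\Sigma\eta,\nabla_\Sigma\Theta\rangle\Big)\da+\int_P\eta^2\langle\nabla_\Sigma\chi,\nabla_\Sigma\Phi(\Theta)\rangle\da .
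\]
Apply Young's inequality and \eqref{restr} to the first integral, and integrate the second by parts.
\end{proof}

\section{Lipschitz regularity of the resolvent}\label{sec:lip}

In this section and the next, $M$ satisfies the assumptions of Theorem \ref{th:A}. A complete manifold satisfies (a), so in case (b) we may assume $\dM\ne\emptyset$. We fix
\[
\kappa=\max\{-K,0\},\qquad\lambda=\kappa+2 .
\]
We first construct the cut-off functions needed in case (b).

\begin{lemma}\label{lem:cutoff}
Assume \emph{(b)}. For every compact $D\subset M$ and every $\ve\in(0,1)$, there are a smooth function $\chi:M\to[0,1]$ and a compactly supported Lipschitz function $\eta:M\to[0,1]$, both equal to $1$ on $D$, such that
\[
|\nabla\eta|\le\ve\ \text{ a.e. on }\supp\chi,\qquad\int_{\supp\eta}\big(|\Hess\chi|+|\nabla\chi|+|\nabla\chi|^2\big)\dv\le\ve .
\]
In particular, the products $\chi\eta$ show that $M$ is $2$-complete.
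\end{lemma}

\begin{proof}
Let $\delta=\dist(\cdot,\dM)$. The balls $B_s(x)$ with $s<\delta(x)$ are relatively compact in $M$, so the local comparison theorems apply to them. Choose $R\ge1/\ve$ and a compact $D'\subset M$ such that every point of $D$ is joined to $o$ by a curve in $D'$ of length at most $R$. Let $r\in(0,1)$ satisfy $20r<\min_{D'}\delta$. Constants in this proof depend only on $n$ and $\kappa$.

Let $\{x_i\}$ be a maximal $r$-separated subset of $\{\delta\ge20r\}$. The balls $B_r(x_i)$ cover this set. By the Bishop--Gromov inequality in $B_{10r}(x_i)$, the balls $B_{2r}(x_i)$ form a locally finite family with bounded overlap. By \cite[Theorem 6.33]{CC}, whose proof is local, there are $\psi_i\in C_c^\infty(B_{2r}(x_i))$ with
\[
0\le\psi_i\le1,\qquad\psi_i=1\text{ on }B_r(x_i),\qquad r|\nabla\psi_i|+r^2|\Delta\psi_i|\le C .
\]
The integrated Bochner formula gives $\int|\Hess\psi_i|^2\le Cr^{-4}\vol B_{2r}(x_i)$. Hence
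\[
\int_M|\Hess\psi_i|\dv\le Cr^{-2}\vol B_{2r}(x_i).
\]
Fix a smooth $F:[0,\infty)\to[0,1]$ with $F(0)=0$ and $F=1$ on $[1,\infty)$, and set $\chi=F(\sum_i\psi_i)$. Then $\chi=1$ on $\{\delta\ge20r\}$ and $\supp\chi\subset\{\delta\ge18r\}$. Only the balls meeting $\{\delta<20r\}$ contribute to the derivatives of $\chi$, so
\[
\int_{\overline{B_{2R}(o)}}\big(|\Hess\chi|+|\nabla\chi|+|\nabla\chi|^2\big)\dv\le Cr^{-2}\vol\big(B_{24r}(\dM)\cap B_{2R+5}(o)\big).
\]
By (b), we can choose $r$ so that the right-hand side is at most $\ve$.

To define $\eta$, consider the continuous metric $g'=\max\{1,r/\delta\}^2g$. A curve leaving every compact subset of $M$ either has infinite $g$-length or converges to a point of $\dM$. In the second case $\int ds/\delta=\infty$ along it. Thus $g'$ is complete, and the $g'$-distance $\varrho$ from $o$ is proper. Moreover $\varrho\ge\dist(o,\cdot)$, $\varrho\le R$ on $D$, and $|\nabla\varrho|\le1$ on $\{\delta>r\}$. The function $\eta=\min\{1,(2-\varrho/R)_+\}$ has the required properties.
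\end{proof}

Thus $M$ is $2$-complete in both cases. We can therefore fix compactly supported Lipschitz functions $\eta_k:M\to[0,1]$, eventually equal to $1$ on each compact set, such that
\begin{equation}\label{eta}
\int_Mv^2|\nabla\eta_k|^2\dv\longrightarrow0\qquad\text{for every }v\in L^2\cap L^\infty .
\end{equation}

\begin{lemma}\label{lem:PP}
We have $W^{1,2}_0(M)=W^{1,2}(M)$. Moreover, if $v\in L^2\cap L^\infty\cap W^{1,2}_{loc}$ satisfies $(\lambda-\Delta)v\ge0$, then $v\ge0$.
\end{lemma}

\begin{proof}
By \eqref{eta}, $\eta_kv\to v$ in $W^{1,2}$ for every bounded $v\in W^{1,2}(M)$. Such functions are dense, which proves the first claim. For the second, let $v_-=\max\{-v,0\}$ and test the inequality with $\eta_k^2v_-$. This gives $\lambda\int\eta_k^2v_-^2\le\int v_-^2|\nabla\eta_k|^2$, and the right-hand side tends to zero.
\end{proof}

The next result is the main step in the proof of Theorem \ref{th:A}.

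\begin{theorem}\label{th:lip}
For every $f\in C_c^\infty(M)$ we have $\|\nabla R_\lambda f\|_\infty\le2\|\nabla f\|_\infty$.
\end{theorem}

\begin{proof}
We may assume $\|\nabla f\|_\infty=1$.

\medskip
\textbf{The approximate problem.} Fix $\tau\in(0,1]$, $\ve\in(0,1)$ and a compact set $D\supset\supp f$. In case (a), take $\eta$ and $b$ from the definition of $q$-completeness, and put $\chi=1$. In case (b), take $\chi$ and $\eta$ from Lemma \ref{lem:cutoff}.

A neighborhood $\Omega\Subset M$ of $\supp\eta$ embeds isometrically in a closed $n$-manifold $P$: double a larger smooth domain and smooth the metric along the seam. We have no control on the curvature of $P\setminus\Omega$, and we shall not need any. Extend $f$ and $\eta$ by zero to $P$; the function $\chi$ matters only near $\supp\eta$.

Let $u$ solve \eqref{cap} on $P$. Write $w=|\nabla u|$ and $\theta=(1+\tau^2)^{-1/2}$, so that $\{\Theta<\theta\}=\{w>1\}$. On this set $W\le\sqrt2\,w$. By \eqref{energy},
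\begin{equation}\label{area}
\int_{\{w>1\}}W\dv\le2\int_P\frac{w^2}{W}\dv\le A:=\frac{2\|f\|_2^2}{\lambda}.
\end{equation}
On $\Omega\cap\{w>1\}$, inequality \eqref{jacobi} gives
\begin{equation}\label{super}
-W\Delta_\Sigma\Theta\ge\tau^2\,\frac{(\lambda-\kappa)w^2-w}{W}\ge\frac{\tau^2}{\sqrt2}\,w .
\end{equation}

\medskip
\textbf{The steep part of the graph is negligible.} We claim that
\begin{equation}\label{steep}
\int_{D\cap\{w>2\}}w\dv\le C\ve ,
\end{equation}
where $C$ may depend on $f$ and $\tau$ but not on $D$, $\ve$ or $P$.

In case (a), let $\gamma=1-2/q\in(0,1)$ and $\phi(t)=(t^{-\gamma}-\theta^{-\gamma})_+$. Then $\phi^2/|\phi'|\le t^{1-\gamma}/\gamma$ on $(0,\theta)$. By \eqref{mass}, \eqref{area} and H\"older's inequality, the right-hand side of \eqref{caccio} is at most
\[
\frac1\gamma\int_{\{w>1\}}W^\gamma|\nabla\eta|^2\dv\le\frac2\gamma\big(A\ve^2+A^\gamma\|b\|_q^2\big)\le C\ve .
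\]

In case (b), let $\phi(t)=(\theta-t)_+$. Then $\phi^2/|\phi'|\le1$ and $0\le\Phi(t)\le t$. By \eqref{mass}, \eqref{restr} and \eqref{area}, the right-hand side of \eqref{caccio} is at most
\[
A\ve^2+\int_{\supp\eta}\big(n|\Hess\chi|+(|H|+2)|\nabla\chi|\big)\dv\le C\ve ,
\]
since $|H|\le2\|f\|_\infty$.

In both cases the integrand on the left of \eqref{caccio} is non-negative, by \eqref{super}. On $\{w>2\}$, the function $\phi(\Theta)$ is bounded below by a positive constant independent of $D$, $\ve$ and $P$. Using \eqref{super} once more we obtain \eqref{steep}.

\medskip
\textbf{Passage to the limit.} Take $\tau_j\to0$ and an exhaustion of $M$ by compact sets $D_j$. For each $j$, choose $\ve$ so small that the corresponding solution $u_j$ satisfies
\[
\int_{D_j\cap\{w_j>2\}}w_j\dv\le1/j .
\]
Let $Y_j$ be the vector field equal to $\nabla u_j$ on $D_j\cap\{w_j\le2\}$ and to zero elsewhere on $M$. By \eqref{energy}, the sequences $u_j1_{D_j}$ and $Y_j$ are bounded in $L^2\cap L^\infty$. Along a subsequence they converge weakly in $L^2$ to some $u_\infty\in L^2\cap L^\infty$ and to some $Y$ with $|Y|\le2$.

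Both $\nabla u_j-Y_j$ and $\nabla u_j/W_j-Y_j$ tend to zero in $L^1_{loc}(M)$. Hence $\nabla u_\infty=Y$ and $(\lambda-\Delta)u_\infty=f$. The function $R_\lambda f$ also lies in $L^2\cap L^\infty$. Applying Lemma \ref{lem:PP} to $\pm(u_\infty-R_\lambda f)$ gives $u_\infty=R_\lambda f$, and so $|\nabla R_\lambda f|\le2$.
\end{proof}

\begin{remark}
In case (a), the estimate above has the same form as the Caccioppoli--H\"older argument of \cite[Theorems 3.1 and 5.1]{PVV}. The gain comes from the capillarity equation, which lets us take the exponent $\gamma$ arbitrarily small.
\end{remark}

\section{The Bochner inequality on the completion}\label{sec:bochner}

Once the resolvent is known to be Lipschitz, the cut-off functions in \eqref{eta} suffice. We begin with the volume growth, which follows from Yau's gradient estimate in integral form.

\begin{lemma}\label{lem:volume}
There is $C$ such that $\vol B_R(o)\le Ce^{CR}$ for all $R>0$.
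\end{lemma}

\begin{proof}
Let $u=R_\lambda f$ with $0\le f\in C_c^\infty(M)$ and $f\not\equiv0$. Then $u$ is smooth, positive and bounded. For $\ve>0$ put $Q=|\nabla\log(u+\ve)|^2$. By Theorem \ref{th:lip}, $Q\in L^2\cap L^\infty$.

Outside $\supp f$ we have $\Delta\log(u+\ve)=a-Q$, where $a=\lambda u/(u+\ve)\in[0,\lambda]$ is an increasing function of $u$. There the Bochner formula gives
\[
\dive\big((u+\ve)^2\nabla Q\big)\ge2(u+\ve)^2\Big(\frac{(Q-a)^2}{n}-\kappa Q\Big).
\]
Choose $C_0>\max_{\supp f}|\nabla\log u|^2$, independent of $\ve$, such that the last bracket is at least $1$ whenever $Q\ge C_0$. Testing with $\eta_k^2(Q-C_0)_+$, we find
\[
2\int_M(u+\ve)^2\eta_k^2(Q-C_0)_+\dv\le\int_M(u+\ve)^2Q^2|\nabla\eta_k|^2\dv .
\]
The right-hand side tends to zero by \eqref{eta}, so $Q\le C_0$. Letting $\ve\to0$ gives $u\ge u(o)e^{-R\sqrt{C_0}}$ on $M\cap B_R(o)$. Since $u\in L^2$, the lemma follows.
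\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Lemma \ref{lem:volume} gives (R1).

The slope of a Lipschitz function on $\bM$ equals the norm of its Riemannian gradient almost everywhere. So the Cheeger energy is at least the Dirichlet integral with domain $W^{1,2}(M)$, and at most the one with domain $W_0^{1,2}(M)$. These agree by Lemma \ref{lem:PP}. This proves (R2), and shows that the generator is the Friedrichs Laplacian.

A function with $|\nabla u|\le1$ a.e. on $M$ has a representative that is $1$-Lipschitz for the length distance, and this representative extends to $\bM$. This is (R3).

To prove (R4), let first $u=R_\lambda f$ with $f\in C_c^\infty(M)$, and put $e=\frac12|\nabla u|^2$. On $M$,
\begin{equation}\label{bochner}
\Delta e\ge|\Hess u|^2+G,\qquad G=\langle\nabla\Delta u,\nabla u\rangle+K|\nabla u|^2 .
\end{equation}
Note that $G\in L^1$, because $\Delta u=\lambda u-f$. Testing \eqref{bochner} with $\eta_k^2$ and using $|\nabla e|\le|\nabla u||\Hess u|$, we get
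\[
\int_M\eta_k^2|\Hess u|^2\dv\le2\|G\|_1+4\int_M|\nabla u|^2|\nabla\eta_k|^2\dv .
\]
By Theorem \ref{th:lip} and \eqref{eta}, it follows that $\Hess u\in L^2$ and $e\in W^{1,2}(M)$.

Let $\vp$ be as in (R4). Test \eqref{bochner} with $\eta_k\vp$, which tends to $\vp$ in $W^{1,2}$. Since $e\in W_0^{1,2}(M)$, we obtain
\[
\int_Me\,\Delta\vp\dv=-\int_M\langle\nabla e,\nabla\vp\rangle\dv\ge\int_M\vp\big(|\Hess u|^2+G\big)\dv .
\]
As $|\Hess u|^2\ge(\Delta u)^2/n$, this gives \eqref{BE}.

A general $u$ in (R4) has the form $R_\lambda f$ with $f\in W^{1,2}(M)$. Both sides of \eqref{BE} depend continuously on $f\in W^{1,2}(M)$, and $C_c^\infty(M)$ is dense in this space. The proof is complete.
\end{proof}

\section{Hausdorff measure, integral bounds and the RCD property}\label{sec:UE}

A covering of the singular set as in Theorem \ref{th:B} may use balls of very different radii. We know nothing about the $g$-Hessians of cut-off functions adapted to these balls. We therefore construct the cut-off functions on the graph itself.

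In the next two lemmas, $g$ is a smooth metric on $N$ satisfying \eqref{UE}, and $\Sigma\subset(N,g)\times\rr$ is the graph of a smooth function $v$ on $N$, with mean curvature $|H|\le1$. The constants $C,c>0$ depend only on $(N,h)$ and $\Lambda$.

The first lemma adapts the classical argument for minimal graphs \cite{Mi,BDM}. We include the proof to show that no derivative of $g$ is involved.

\begin{lemma}\label{lem:sobolev}
The intrinsic balls of $\Sigma$ of radius $s$ have area at most $Cs^n$. Moreover, for every smooth $\psi$,
\[
\|\psi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma\big(|\nabla_\Sigma\psi|+|\psi|\big)\da .
\]
\end{lemma}

\begin{proof}
Here $W=\sqrt{1+|\nabla v|^2}$ and $\dive(\nabla v/W)=H$. Let $\eta$ be a cut-off function equal to $1$ on the $g$-ball $B_s(x)$, vanishing outside $B_{2s}(x)$, with $|\nabla\eta|\le1/s$. Test the equation with $\eta$ times the truncation of $v-v(x)$ at the levels $\pm s$. This gives
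\[
\int_{B_s(x)\cap\{|v-v(x)|<s\}}\frac{|\nabla v|^2}{W}\dv\le(1+s)\vol B_{2s}(x)\le Cs^n .
\]
The domain of integration contains the intrinsic ball of radius $s$, and $W\le1+|\nabla v|^2/W$. The area bound follows.

Extend $\nu$ to $N\times\rr$ by vertical translation, and let $\omega$ be its contraction with the volume form. This $n$-form has norm $1$ and restricts to the area form of $\Sigma$. Cover $N$ by finitely many coordinate cubes $Z=(-\ell,\ell)^n$ taken from a fixed atlas. On $Z\times\rr$ we have $\dive\nu=-H$, so
\[
d\omega=a(x)\,dx_1\wedge\dots\wedge dx_n\wedge dt,\qquad|a|\le C .
\]
Consequently, the form
\[
\omega'=\omega-\Big(\int_0^{x_1}a(y,x_2,\dots,x_n)\,dy\Big)dx_2\wedge\dots\wedge dx_n\wedge dt
\]
is closed, and hence exact, on $Z\times\rr$. Fix $\ell$ so small that $|\omega'-\omega|\le\frac12$.

Let $E\subset\Sigma\cap(Z\times\rr)$ be a compact smooth domain. By the Euclidean isoperimetric inequality of Federer and Fleming \cite{FF}, $\partial E$ bounds an integral current $T$ of mass at most $C|\partial E|^{n/(n-1)}$. Projecting onto the convex hull of $\partial E$, we may assume that $T$ has compact support in $Z\times\rr$. Then
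\[
\tfrac12|E|\le\int_E\omega'=T(\omega')\le C|\partial E|^{n/(n-1)} .
\]
The coarea formula gives the Sobolev inequality for functions supported over $Z$. A fixed partition of unity on $N$ gives the general case.
\end{proof}

\begin{lemma}\label{lem:zeta}
Let $U=\bigcup_jB_{r_j}(x_j)$ be a finite union of $h$-balls with $r_j\le1$. There is a smooth function $\zeta\ge0$ on $\Sigma$ such that
\[
\zeta\ge1\text{ on }U,\qquad\int_N\big(\zeta+(\Delta_\Sigma\zeta)_+\big)\dv\le C\sum_jr_j^{\,n-2}.
\]
\end{lemma}

Note that the integral is taken with respect to $\dv$, and not $\da$.

\begin{proof}
The Sobolev inequality of Lemma \ref{lem:sobolev} implies that the heat kernel of $\Sigma$ satisfies
\[
p_t(x,y)\le Ct^{-n/2}\exp\big(-\dist_\Sigma(x,y)^2/5t\big),\qquad0<t\le1;
\]
see \cite{Da,Gr}. Let $0\le\psi\le1$ and $d=\dist_h(x,\supp\psi)$. Since $\dist_\Sigma\ge\Lambda^{-1/2}\dist_h$, the area bound gives
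\[
e^{t\Delta_\Sigma}\psi(x)\le Ce^{-cd^2/t}
\]
for $t\le1$. The same holds trivially for $t\ge1$, because $d$ is bounded. Integrating against $\mu e^{-\mu t}dt$, we obtain
\begin{equation}\label{tail}
\mu(\mu-\Delta_\Sigma)^{-1}\psi(x)\le Ce^{-cd\sqrt\mu}\qquad\text{for all }\mu>0 .
\end{equation}

It suffices to treat one ball $B_r=B_r(x_j)$ and to add up the resulting functions. Take a smooth $\psi:N\to[0,1]$ equal to $1$ on $B_{2r}$ and supported in $B_{3r}$. For $L\ge1$, set
\[
\mu=L^2/r^2,\qquad\zeta=2\mu(\mu-\Delta_\Sigma)^{-1}\psi .
\]
Applying \eqref{tail} to $1-\psi$ gives $2-\zeta\le Ce^{-cL}$ on $B_r$. Fix $L$ so large that $\zeta\ge1$ on $B_r$. Applying \eqref{tail} to $\psi$ gives
\[
\int_N\zeta\dv\le C\int_Ne^{-c\,\dist_h(x,B_{3r})/r}\dv(x)\le Cr^n .
\]
Finally $\Delta_\Sigma\zeta\le\mu\zeta$, so that $\int_N(\Delta_\Sigma\zeta)_+\dv\le Cr^{n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
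Let $\Delta$ be the generator of the form $\int|du|_g^2\dv_g$ on $W^{1,2}(N)$. Fix $\mu>0$ and $f,\psi\in C^\infty(N)$ with $0<\psi\le1$. We first prove \eqref{BE} for
\[
u=(1-\Delta)^{-1}f,\qquad\vp=\mu(\mu-\Delta)^{-1}\psi .
\]
Constants may now depend on these data, but not on $k$.

Let $\ve_k\to0$ be positive upper bounds for the quantities in \eqref{deficit}, and put $\tau_k=\ve_k^{1/4}$. Let $u_k$ solve \eqref{cap} on $(N,g_k)$ with $\lambda=1$ and $\tau=\tau_k$. We write $\Sigma_k$, $W_k$, $\Theta_k$ and $\dv_k$ for the corresponding objects. For large $k$, the mean curvature of $\Sigma_k$ is at most $2\tau_k\|f\|_\infty\le1$ in absolute value. Define
\[
\vp_k=\mu(\mu-\Delta_{\Sigma_k})^{-1}\psi .
\]
By the maximum principle, $\min\psi\le\vp_k\le1$, and so $|\Delta_{\Sigma_k}\vp_k|\le\mu$.

\medskip
\textbf{Convergence of the solutions.} By \eqref{energy}, $u_k$ is uniformly bounded and the forms $\alpha_k=W_k^{-1/2}du_k$ are bounded in $L^2$. Moreover
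\begin{equation}\label{W}
\frac{W_k-1}{\tau_k^2}=\frac{W_k}{W_k+1}\,|\alpha_k|_{g_k}^2 .
\end{equation}
Hence $W_k\to1$ in $L^1$, and $W_k^{\pm1/2}\to1$ in $L^2$.

Suppose that $u_k\rightharpoonup u_\infty$ and $\alpha_k\rightharpoonup\alpha$ in $L^2$ along a subsequence. Then both $du_k=W_k^{1/2}\alpha_k$ and $du_k/W_k=W_k^{-1/2}\alpha_k$ differ from $\alpha_k$ by terms tending to zero in $L^1$. Thus $\alpha=du_\infty$. Since $g_k\to g$ boundedly and almost everywhere, we can pass to the limit in the weak form of \eqref{cap}. We find $u_\infty=u$.

The identity in \eqref{energy} now gives
\[
\int_N\big(u_k^2+|\alpha_k|_{g_k}^2\big)\dv_k\longrightarrow\int_Nfu\dv_g=\int_N\big(u^2+|du|_g^2\big)\dv_g .
\]
Together with the weak convergence, this yields
\begin{equation}\label{strong}
u_k\to u\quad\text{and}\quad\alpha_k\to du\qquad\text{strongly in }L^2 .
\end{equation}

\medskip
\textbf{Convergence of the test functions.} The equation for $\vp_k$ reads
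\[
\int_N\langle A_kd\vp_k,d\eta\rangle_{g_k}\dv_k=\mu\int_N(\psi-\vp_k)\,\eta\,W_k\dv_k\qquad\text{for all }\eta\in C^\infty(N).
\]
Here $A_k$ is $g_k$-symmetric, with eigenvalues $W_k$ and $1/W_k$. In particular $A_k^{\pm1/2}\to\mathrm{Id}$ in $L^2$.

Taking $\eta=\vp_k$ shows that $\beta_k=A_k^{1/2}d\vp_k$ is bounded in $L^2$. As before, $d\vp_k$ and $A_kd\vp_k$ differ from $\beta_k$ by terms tending to zero in $L^1$. So $\vp_k$ is bounded in $W^{1,1}$, hence precompact in $L^1$. Every limit lies in $W^{1,2}$ and solves the equation defining $\vp$. Therefore
\begin{equation}\label{test}
\vp_k\to\vp\quad\text{and}\quad\Delta_{\Sigma_k}\vp_k=\mu(\vp_k-\psi)\to\Delta\vp\qquad\text{boundedly and in }L^1 .
\end{equation}

\medskip
\textbf{The Bochner inequality.} Since $\tau_k^2|du_k|_{g_k}^2/W_k^2\le1$, inequality \eqref{jacobi} gives
\begin{equation}\label{jacobik}
-W_k\Delta_{\Sigma_k}\Theta_k\ge\tau_k^2\,\mathcal B_k-\rho_{g_k},
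\end{equation}
where
\[
\mathcal B_k=\frac{(u_k-f)^2}{n}+|\alpha_k|_{g_k}^2-\frac{\langle df,\alpha_k\rangle_{g_k}}{W_k^{1/2}}+K\frac{|\alpha_k|_{g_k}^2}{W_k}.
\]
By \eqref{strong}, $\mathcal B_k$ converges in $L^1$ to
\[
\mathcal B=\frac{(\Delta u)^2}{n}+\langle d\Delta u,du\rangle_g+K|du|_g^2 .
\]

For large $k$, let $\zeta_k$ be given by Lemma \ref{lem:zeta} for $\Sigma_k$ and $U_k$. Put $\xi_k=(\vp_k-\zeta_k)_+$. Then $0\le\xi_k\le1$, $\xi_k=0$ on $U_k$, and $\xi_k\to\vp$ in $L^1$. Kato's inequality on $\Sigma_k$ states that
\[
\Delta_{\Sigma_k}\xi_k\ge1_{\{\vp_k>\zeta_k\}}\Delta_{\Sigma_k}(\vp_k-\zeta_k)
\]
in the sense of distributions. We test it with $\Theta_k$ and use \eqref{jacobik} and \eqref{mass}:
\begin{align*}
\tau_k^2\int_N\xi_k\mathcal B_k\dv_k-\ve_k
&\le-\int_N\xi_k\,(\Delta_{\Sigma_k}\Theta_k)\,W_k\dv_k\\
&\le-\int_{\{\vp_k>\zeta_k\}}\Delta_{\Sigma_k}(\vp_k-\zeta_k)\dv_k\\
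&\le-\int_N\Delta_{\Sigma_k}\vp_k\dv_k+\mu\,\vol_{g_k}\{\zeta_k\ge\min\psi\}+\int_N(\Delta_{\Sigma_k}\zeta_k)_+\dv_k .
\end{align*}
By Lemma \ref{lem:zeta}, the last two terms are at most $C\ve_k$. Also $\int_N(\Delta_{\Sigma_k}\vp_k)W_k\dv_k=0$, because $\Sigma_k$ is closed. Dividing by $\tau_k^2$, we arrive at
\[
\int_N\xi_k\mathcal B_k\dv_k\le\int_N\frac{W_k-1}{\tau_k^2}\,\Delta_{\Sigma_k}\vp_k\dv_k+C\ve_k^{1/2}.
\]
By \eqref{W} and \eqref{strong}, $(W_k-1)/\tau_k^2\to\frac12|du|_g^2$ in $L^1$. Letting $k\to\infty$ and using \eqref{test}, we obtain \eqref{BE} for the pair $(u,\vp)$.

By continuity, the inequality extends to all $f\in W^{1,2}(N)$. By homogeneity and bounded approximation almost everywhere, it extends to all $0\le\psi\in L^\infty$. If now $\vp$ is any test function as in (R4), take $\psi=\vp$ and let $\mu\to\infty$. The functions $\mu(\mu-\Delta)^{-1}\vp$ and their Laplacians $\mu(\mu-\Delta)^{-1}\Delta\vp$ converge to $\vp$ and $\Delta\vp$, boundedly and in $L^2$. Thus \eqref{BE} holds in full for the form $\int|du|_g^2\dv_g$.

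\medskip
\textbf{Identification of the Cheeger energy.} The distance $d_g$ is the intrinsic distance of this strongly local Dirichlet form, and it is bi-Lipschitz to $\dist_h$. By \cite[Theorem 3.14]{AGS}, the form equals the Cheeger energy of $(N,d_g,\dv_g)$ provided it is \emph{upper regular}. This means that each $f$ in a dense subset of $W^{1,2}$ is an $L^2$-limit of continuous functions $f_j\in W^{1,2}$ with $|df_j|_g\le G_j$, where the $G_j$ are bounded and upper semicontinuous and $\limsup_j\int G_j^2\le\int|df|_g^2$.

Let $f$ be smooth. By \cite[Corollary 2.3]{AGS}, inequality \eqref{BE} implies
\[
|d(e^{t\Delta}f)|_g^2\le e^{-2Kt}e^{t\Delta}\big(|df|_g^2\big).
\]
Both $e^{t\Delta}f$ and the right-hand side are continuous, by the De Giorgi--Nash theorem. Letting $t\to0$ proves upper regularity. Hence (R2) and (R4) hold. Property (R3) follows from the definition of $d_g$, and (R1) is trivial.
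\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Cover the compact set $S$ by a finite union $U_k$ of balls centered on $S$, with $\sum_jr_{k,j}^{\,n-2}<1/k$. Let $\sigma_k:N\to[0,1]$ be smooth, supported in $U_k$ and equal to $1$ near $S$. The metrics
\[
g_k=\sigma_kh+(1-\sigma_k)g
\]
are smooth, satisfy \eqref{UE}, and converge to $g$ on $N\setminus S$. Moreover $\rho_{g_k}=0$ outside $U_k$. So Theorem \ref{th:C} applies.

It remains to identify the distance. Since $\mathcal H^{n-1}(S)=0$, almost every coordinate segment misses $S$. Hence the $g$-length distance of $N\setminus S$ is bi-Lipschitz to $\dist_h$, and its completion is $N$. A Lipschitz function is $1$-Lipschitz for this distance exactly when $|du|_g\le1$ almost everywhere. The distance is therefore $d_g$.
\end{proof}

\section{Singular sets of codimension two}\label{sec:sharp}

One classical example shows that all the thresholds above are sharp.

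\begin{example}
Let $Y$ be the flat surface obtained by identifying the opposite sides of a regular octagon. It has a single cone point $y_0$, of angle $6\pi$, near which the metric is $dr^2+9r^2d\vartheta^2$. Put
\[
N=Y\times\mathbb T^{n-2},\qquad S=\{y_0\}\times\mathbb T^{n-2}.
\]
The product metric $g$ is uniformly Euclidean on $N$ and flat on $M=N\setminus S$.

The space $(N,d_g,\dv_g)$ is not $\RCD(K,n)$ for any $K$. Indeed, let $x\in S$ and let $\omega_n$ be the volume of the Euclidean unit ball. The Bishop--Gromov inequality at regular points tending to $x$ would give $\vol B_r(x)\le(1+o(1))\omega_nr^n$ as $r\to0$. But $\vol B_r(x)=3\omega_nr^n$ for small $r$. On the other hand:
\begin{itemize}
\item Logarithmic cut-off functions show that $M$ is $2$-parabolic. So Theorem \ref{th:A}(a) fails for $q=2$.
\item For small $r$, $\vol B_r(S)$ is a constant multiple of $r^2$, and $\mathcal H^{n-2}(S)<\infty$. So ``zero'' cannot be replaced by ``finite'' in Theorem \ref{th:A}(b) or in Theorem \ref{th:B}.
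\item Smoothing the cone point at scale $1/k$ gives metrics $g_k\to g$ which satisfy \eqref{UE} uniformly, with $\int|\ric_{g_k}|^s\le Ck^{2s-2}$. So in Theorem \ref{th:C} the space $L^1$ cannot be replaced by $L^s$ with $s<1$, and boundedness in $L^1$ is not enough.
\end{itemize}
\end{example}

\begin{remark}
The hypotheses are sufficient but not necessary, since cone angles smaller than $2\pi$ are compatible with the $\RCD$ condition \cite{BKMR}. We do not know whether Theorem \ref{th:A} holds under a condition of Hausdorff type, in codimension exactly $2$, on an arbitrary Cauchy boundary. Our proof of Theorem \ref{th:B} uses \eqref{UE} in an essential way in Lemma \ref{lem:sobolev}.
\end{remark}

\section{Comparison geometry and distributional curvature bounds}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:comparison}]
The statements in (ii) hold on every $\mathrm{CD}(K,n)$ space \cite{St}, and (iii) is the splitting theorem for $\RCD(0,n)$ spaces \cite{Gi}.

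For (i), we may assume $\dM\neq\emptyset$. Fix $x\in M$ and a compact set $E\subset M$ of positive volume. By the measure contraction property of $\RCD(K,n)$ spaces (see \cite{St,CM}), there is a probability measure $\pi$ on the minimizing geodesics $\gamma:[0,1]\to\bM$ issuing from $x$ with the following properties. The law of $\gamma(1)$ is the normalized volume of $E$, and the law of $\gamma(t)$ is at most $Ct^{-n}\dv$.

These geodesics have length at most some $L$, so they stay in a fixed ball $B$. They also stay in $M$ up to some fixed time $t_0>0$. Extend the functions $\eta_k$ of \eqref{eta} by zero to $\bM$, and take $k$ so large that $\eta_k=1$ on $E$. Along a geodesic that meets $\dM$, the function $\eta_k$ goes from $0$ to $1$ during $[t_0,1]$. Hence
\[
\pi\{\gamma\text{ meets }\dM\}\le L\int\!\!\int_{t_0}^1|\nabla\eta_k|(\gamma(t))\,dt\,d\pi(\gamma)\le CLt_0^{-n}\int_B|\nabla\eta_k|\dv .
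\]
Since $B$ has finite volume, the right-hand side tends to zero by \eqref{eta}. Thus almost every point of $E$ is joined to $x$ by a minimizing geodesic in $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GT}]
In coordinates, the Ricci tensor has the form
\[
\ric_g=\partial\big(a(g)\partial g\big)+\mathcal Q(g,\partial g).
\]
Here $a$ is smooth, and $\mathcal Q$ is quadratic in $\partial g$ with coefficients smooth in $g$. In a chart, let $g_\ve=g*\varrho_\ve$, where $\varrho_\ve\ge0$ is a standard mollifier. Locally, $g_\ve\to g$ in $W^{1,2}$ and boundedly almost everywhere, and
\begin{equation}\label{moll}
\|g_\ve-g\|_2=O(\ve),\qquad\|\partial^2g_\ve\|_2=o(1/\ve).
\end{equation}
It follows that $\partial\big((a(g_\ve)-a(g))\partial g_\ve\big)\to0$ and $\mathcal Q(g_\ve,\partial g_\ve)\to\mathcal Q(g,\partial g)$ in $L^1_{loc}$. Since $a(g)\in W^{1,2}$ and $\partial g\in L^2$, the commutator lemma of \cite[Lemma II.1]{DL} gives
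\[
\partial\big(a(g)\partial g_\ve-(a(g)\partial g)*\varrho_\ve\big)\to0\quad\text{in }L^1_{loc}.
\]
Therefore $\ric_{g_\ve}-\ric_g*\varrho_\ve\to0$ in $L^1_{loc}$. By hypothesis $\ric_g*\varrho_\ve\ge Kg_\ve$, so $\rho_{g_\ve}\to0$ in $L^1_{loc}$.

Now take a finite partition of unity $\{\sigma_i\}$ subordinate to charts. Let $g^i_\ve$ be the mollification in the $i$-th chart, and put $\tilde g_\ve=\sum_i\sigma_ig^i_\ve$. These metrics satisfy \eqref{UE} with a uniform constant and converge to $g$ almost everywhere. Expand the difference $\ric_{\tilde g_\ve}-\sum_i\sigma_i\ric_{g^i_\ve}$. It consists of three kinds of terms:
\begin{itemize}
\item the terms $\sigma_i\big(a(\tilde g_\ve)-a(g^i_\ve)\big)\partial^2g^i_\ve$, which tend to zero in $L^1$ by \eqref{moll};
\item the terms coming from $\partial^2\tilde g_\ve$ in which a derivative falls on $\sigma_i$, whose sum tends to zero because $\sum_i\sigma_i=1$;
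\item the terms quadratic in first derivatives, whose $L^1$-limits cancel.
\end{itemize}
Hence $\rho_{\tilde g_\ve}\to0$ in $L^1(N)$, and Theorem \ref{th:C} applies with $U_k=\emptyset$.
\end{proof}

\end{document}
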